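# Propositional realizability logic is not arithmetical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of the propositional logic of Kleene's realizability in its four usual versions. The absolutely realizable formulas, which form the propositional logic of the effective topos, are $\Pi^1_1$-complete. The uniformly realizable and the effectively realizable formulas are $\Sigma^0_2$-complete relative to true arithmetic. The irrefutable formulas are $\Pi^0_1$-complete relative to true arithmetic. The four logics are distinct, and none is decidable or recursively axiomatizable.

## 1. Introduction

Nakov and Quadrellaro [NQ] study logics that are not closed under substitution through their *schematic fragments*, the principles all of whose substitution instances are valid. Their main example is inquisitive logic, whose schematic fragment is Medvedev's logic [CR]. That logic was recently proved undecidable [Pa, AK]. We solve an older problem of the same kind: how complex is the set of propositional schemata valid under Kleene's realizability [K]?

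Write $e\cdot a$ for the result of running program $e$ on input $a$. A *valuation* $V$ assigns a subset of $\mathbb N$ to each propositional variable. Define $|\varphi|=|\varphi|_V$ by $|p|=V(p)$, $|\bot|=\varnothing$, and

$$
\begin{aligned}
|A\wedge B|&=\{\langle a,b\rangle: a\in|A|,\ b\in|B|\},\\
|A\vee B|&=\{\langle 0,a\rangle:a\in|A|\}\cup\{\langle1,b\rangle:b\in|B|\},\\
|A\to B|&=\{e: e\cdot a\text{ is defined and lies in }|B|\text{ for all }a\in|A|\}.
\end{aligned}
$$

These are Kleene's clauses for the connectives. There are four usual notions of validity (see [P09, CSSV]).

* $\varphi\in L_{\rm abs}$ (*absolutely realizable*) if one number lies in $|\varphi|_V$ for all $V$. This is validity in the effective topos [vO].
* $\varphi\in L_{\rm unif}$ (*uniformly realizable*) if one number realizes every closed arithmetical instance of $\varphi$.
* $\varphi\in L_{\rm eff}$ (*effectively realizable*) if an algorithm computes a realizer from each closed arithmetical instance.
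* $\varphi\in L_{\rm irr}$ (*irrefutable*) if the universal closure of every arithmetical instance is realizable.

Clearly $L_{\rm abs}\subseteq L_{\rm unif}\subseteq L_{\rm eff}\subseteq L_{\rm irr}$.

**Previous results.** Rose [R] showed in 1953 that realizability validates more than intuitionistic propositional logic. Later work, surveyed in [P09], found further realizable formulas and described fragments, but gave no description of the whole logic. Its decidability is posed as Problem 6.7 in [AK]. The related logics of Medvedev and Skvortsov are undecidable, but they are respectively co-r.e. and r.e. [Pa, AK].

Much more was known for *predicate* formulas. Plisko proved that predicate realizability logic is not arithmetical [P77], that its absolute version is $\Pi^1_1$-complete [P84], and that its irrefutable version is $\Pi^0_1(\varnothing^{(\omega)})$-complete [P99]. Here $\varnothing^{(\omega)}$ is equivalent to the set of true arithmetical sentences. We show that this complexity is already present without quantifiers.

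**Theorem 1.** *With respect to many-one reductions:*

1. *$L_{\rm abs}$ is $\Pi^1_1$-complete.*
2. *$L_{\rm unif}$ and $L_{\rm eff}$ are $\Sigma^0_2(\varnothing^{(\omega)})$-complete.*
3. *$L_{\rm irr}$ is $\Pi^0_1(\varnothing^{(\omega)})$-complete.*
4. *$L_{\rm abs}\subsetneq L_{\rm unif}\subsetneq L_{\rm eff}\subsetneq L_{\rm irr}$.*
5. *Every set $L$ with $L_{\rm abs}\subseteq L\subseteq L_{\rm irr}$ is $\Pi^0_1(\varnothing^{(\omega)})$-hard. In particular, it is not arithmetical, so it is neither decidable nor recursively axiomatizable.*

We also show that the propositional logic of Markov's arithmetic is undecidable (Corollary 17). We do not settle the finite model property, which Problem 6.7 of [AK] also asks about.

**Method.** We construct an implication whose realizer experiments with a given realizer of the premise. If the experiments never produce an answer, their outcomes describe a model of a weak arithmetic. A second layer of the formula forces certain elements of this model to be standard. A third layer separates the different notions of uniformity.

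The use of Tennenbaum's argument to obtain standardness comes from Plisko's work on predicate logic. Racing computations against each other goes back to Rose. Representing the coordinates of a tuple by different "colours" was suggested by team semantics and by the tiling reductions for Medvedev's logic.

## 2. Conventions and the reduction theorem

Pairing is a bijection. In $\langle i,a\rangle$ we call $i$ the *tag* and $a$ the *body*. Finite conjunctions are realized by tuples. A finite disjunction with labelled disjuncts is realized by pairs $\langle\text{label},\text{realizer}\rangle$. These conventions differ from iterated binary connectives by computable translations independent of $V$.

For a possibly divergent expression $E$, let $[E]$ be a program that ignores its input and evaluates $E$. The number $[E]$ is obtained without evaluating $E$. To *race* computations is to dovetail them and return the first value produced.

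A family $(V_x)_{x\in\mathbb N}$ of valuations of finitely many variables is *arithmetical* if each relation $y\in V_x(p)$ is arithmetical. The same term applies to a single valuation.

**Lemma 2.**

* *$\varphi\in L_{\rm unif}$ iff one number lies in $|\varphi|_V$ for all arithmetical $V$.*
* *$\varphi\in L_{\rm eff}$ iff a member of $|\varphi|_V$ can be computed from any arithmetical definition of $V$.*
* *$\varphi\in L_{\rm irr}$ iff for every arithmetical family there is $e$ with $e\cdot x\in|\varphi|_{V_x}$ for all $x$.*

*Proof.* The realizers of an arithmetical formula form an arithmetical family, whose definition is computable from the formula.

Conversely, let $\theta(x,y)$ define $y\in V_x(p)$. We may take $\theta$ without $\vee$ and $\exists$. Such sentences are realizable exactly when true [T, §3.2]. Thus the realizers of $\exists y\,\neg\neg\theta(x,y)$ form the set $V_x(p)\times\mathbb N$. Fixed programs translate in both directions between any set $A$ and $A\times\mathbb N$. By induction they lift to fixed translations between the corresponding values of $\varphi$. ∎

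Let $(T_n)$ be a primitive recursive sequence of nonempty subtrees of $\mathbb N^{<\mathbb N}$. Paths are always infinite. Put

$$
\kappa(c)=\min\{n: T_n\text{ has no }\varnothing^{(c)}\text{-computable path}\}\in\mathbb N\cup\{\infty\}.
$$

**Theorem 3.** *From a primitive recursive definition of $(T_n)$ one can compute a propositional formula $\Phi$ such that:*

* *(a) $\Phi\in L_{\rm abs}$ iff some $T_n$ has no path;*
* *(b) $\Phi\in L_{\rm unif}$ iff $\kappa$ is bounded by a constant;*
* *(c) $\Phi\in L_{\rm eff}$ iff $\kappa$ is bounded by a total computable function;*
* *(d) $\Phi\in L_{\rm irr}$ iff $\kappa$ is everywhere finite.*

Fix $(T_n)$ for Sections 3–6.

## 3. Arithmetic with one variable of each sort

A *node* is a code of a pair $(n,\tau)$ with $\tau\in T_n$. Let $\operatorname{root}(n)$ code $(n,\varnothing)$. Let $R(a,b)$ say that the node $b$ is a child of the node $a$.

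Fix primitive recursive relations $J_0,J_1$ such that the sets $P_i=\{m:\exists z\,J_i(m,z)\}$ are the usual disjoint, recursively inseparable pair $\{m:m\cdot m=i\}$. Let $B(y,m)$ mean $\exists z\le y\ J_0(m,z)$.

Take a finite list of primitive recursive functions containing $0$, successor $S$, $\operatorname{root}$, the characteristic functions of $R,J_0,J_1,B,\le$, and all functions used in their definitions. Let $U$ be the following finite theory with equality. It contains the defining equations, the equivalences linking the five relations to their characteristic functions, $0\ne S0$, and the universal closures of

$$
0\le y,\qquad z\le y\wedge z\ne y\to Sz\le y,
$$
$$
J_0(x,z)\wedge z\le y\to B(y,x),\qquad
J_1(x,z)\wedge z\le y\to\neg B(y,x).
$$

It is true in $\mathbb N$. In every model $\mathfrak M$ of $U$, the listed functions and relations are correct on numerals. In particular the numerals are distinct. We identify them with natural numbers and call them *standard*. The last four axioms give:

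> **(U)** Suppose $a\in\mathfrak M$ differs from all $m'<z$. If $J_0(m,z)$ holds, then $\mathfrak M\models B(a,m)$. If $J_1(m,z)$ holds, then $\mathfrak M\models\neg B(a,m)$.

Now replace functions by their graphs, writing Zero, Succ and Root for those of $0$, $S$ and root. Then $U$ consists of totality axioms and finitely many sentences $\forall\vec x\,\neg K$, where $K$ is a conjunction of literals.

Let $\rho\ge2$ bound all arities. Choose $k$ so that $k-2\ge3\rho$ and the axioms use only $x_1,\dots,x_{k-2}$. Call $1,\dots,k$ *sorts*. The sorts $u=k-1$ and $v=k$ are *path sorts*, and the others are *main sorts*.

An *atom* is an atomic formula, possibly an equality, in $x_1,\dots,x_k$. Write $\bar\alpha$ for the negation of the atom $\alpha$, and $I(\cdot)$ for the set of indices of the variables in a formula. The *forbidden conjunctions* are:

* the conjunctions $K$ from $U$;
* $x_i\ne x_i$;
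* $x_i=x_j\wedge\alpha\wedge\bar\beta$, where $\beta$ results from the atom $\alpha$ by replacing some occurrences of $x_i$ by $x_j$.

There are finitely many of them, and none is satisfiable in $\mathbb N$.

A *demand* is a pair $(\alpha,j)$ with $j\in I(\alpha)$. Its set of *parameter sorts* is $I=I(\alpha)\setminus\{j\}$. It stands for $\forall(x_i)_{i\in I}\,\exists x_j\,\alpha$. The three *counting demands* are

$$
(\mathrm{Zero}(x_1),1),\qquad(\mathrm{Succ}(x_1,x_2),2),\qquad(\mathrm{Succ}(x_2,x_1),1).
$$

We use three lists of demands.

* **Level 1:** the totality axioms, and $(x_i=x_j,\,j)$ for every main sort $j$ and every sort $i\ne j$.
* **Level 2:** the counting demands, $(R(x_u,x_v),v)$ and $(R(x_v,x_u),u)$.
* **Level 3:** the counting demands, $(\mathrm{Root}(x_1,x_u),u)$ and $(\mathrm{Root}(x_2,x_u),u)$.

Demands of levels 2 and 3 have at most one parameter.

A *sorted model* consists of disjoint sets $A_1,\dots,A_k$ and a truth value for each atom $\alpha$ at each tuple in $\prod_{i\in I(\alpha)}A_i$. We require that no forbidden conjunction is satisfied and that all level 1 demands hold.

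**Lemma 4.** *For every sorted model there are $\mathfrak M\models U$ and a map $\pi:\bigcup_iA_i\to\mathfrak M$ that preserves the truth values of atoms and is onto on each main sort.*

*Proof.* For elements of different sorts, write $a\approx b$ if the corresponding equality atom is true. This relation is symmetric, and it is transitive on triples of three different sorts. Every element has a $\approx$-neighbour in every other main sort.

Suppose $a,a'$ have the same sort, $a\approx b\approx a'$, and $a\approx c$. We claim $a'\approx c$. If $b,c$ have different sorts, transitivity gives $b\approx c$ and then $a'\approx c$. Otherwise choose $d\approx a$ of a third sort. The first case gives $a'\approx d$, and transitivity gives $d\approx c$, so $a'\approx c$.

Thus two elements of one sort with a common neighbour have the same neighbours. Adding all such pairs to $\approx$ gives an equivalence relation, and each class meets every main sort. Let $\pi$ be the quotient map. The quotient is nonempty by the totality axiom for Zero.

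Call a tuple *admissible* if its entries of the same sort coincide. An admissible $s$-tuple gives a truth value to each $s$-ary relation symbol. Given two coordinatewise equivalent admissible tuples, choose a third equivalent tuple in $s$ distinct main sorts used by neither. Move either tuple to the third, one entry at a time. The forbidden conjunctions for equality show that no step changes the truth value.

So the relations are well defined on the quotient, and equality is interpreted by identity. The axioms of $U$ hold because they use only main sorts. ∎

## 4. The formula

Define finite sets of *modes*:

$$
C_0=\{0,\dots,k\},\quad C_1=C_0\cup\{w_1\},\quad
C_2=C_1\cup\{s_2,w_2\},\quad C_3=C_2\cup\{s_3,w_3\}.
$$

Put $s_1=0$. Members of $C_0$ are *colours*, and $w_1,w_2,w_3$ are *waiting modes*.

Nonemptiness of $|A|$ obeys the classical truth tables, and $|\neg\neg A|$ is $\mathbb N$ or $\varnothing$. Reserve enough variables, and partition their possible emptiness patterns into nonempty classes indexed by $C_3$. Every valuation then has exactly one mode. For each $S\subseteq C_3$, a doubly negated Boolean combination $\mathsf M_S$ of the reserved variables satisfies

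$$
|\mathsf M_S|=\begin{cases}\mathbb N&\text{if the mode is in }S,\\ \varnothing&\text{otherwise.}\end{cases}
$$

Write $\mathsf M_c=\mathsf M_{\{c\}}$ and $\mathsf N_c=\mathsf M_{C_3\setminus\{c\}}$.

Take further variables $f$, $q_1,\dots,q_k$, and $p_\lambda$ for each literal $\lambda$. Put

$$
d_i=\mathsf M_{\{i,w_1,w_2,w_3\}}\to q_i,\qquad D_I=\bigwedge_{i\in I}d_i .
$$

For a demand $(\alpha,j)$ with parameter sorts $I$, define $X^1$ and $Y^1$ as follows. The formula $G^1$ does not depend on the demand.

$$
\begin{aligned}
X^1&=\mathsf N_0\vee\mathsf N_j\vee p_{\bar\alpha}&&\text{with labels }0,\ j,\ *,\\
Y^1&=\mathsf N_0\vee(\mathsf M_j\to f)\vee\bigvee_{i\in I}\mathsf N_i&&\text{with labels }0,\ j,\ i\in I,\\
G^1&=\bigvee_{c\in C_0}(\mathsf M_c\to f)&&\text{with labels }c\in C_0.
\end{aligned}
$$

For $Q\in\{X,Y,G\}$ and $\ell=2,3$, put

$$
Q^\ell=(\mathsf M_{C_{\ell-1}}\to Q^{\ell-1})\vee\mathsf N_{s_\ell},
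$$

with labels left and right. Let $\Gamma_1=C_1\cup\{w_2\}$, $\Gamma_2=C_2$ and $\Gamma_3=C_3$.

Let $H$ be the conjunction of the following hypotheses.

* **(Dec)** For each atom $\alpha$: $\quad D_{I(\alpha)}\to p_\alpha\vee p_{\bar\alpha}$, with labels $\alpha,\bar\alpha$.
* **(Con)** For each forbidden $K$: $\quad\bigwedge_{\lambda\in K}p_\lambda\to\bigvee_{i\in I(K)\cup\{0\}}\mathsf N_i$, with labels $i$.
* **(Sig)** For $\ell=1,2,3$: $\quad\mathsf M_{C_\ell\setminus\{w_\ell\}}\to\mathsf N_{s_\ell}\vee\mathsf M_{s_\ell}$.
* **(Dem)** For each $\ell$ and each demand of level $\ell$: $\quad\mathsf M_{\Gamma_\ell}\wedge D_I\wedge(d_j\to X^\ell)\to Y^\ell$.

Finally, let
$$\Phi=H\to G^3.$$

## 5. Realizing $\Phi$

Let $V''$ be the double Turing jump of the join of the finitely many sets $V(p)$, for $p$ occurring in $\Phi$.

**Proposition 5.** *There is a computable sequence $(e_n)$ such that $e_n\in|\Phi|_V$ whenever one of $T_0,\dots,T_n$ has no $V''$-computable path.*

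Fix $n$ and a number $h$, read as a tuple of programs for the hypotheses. All algorithms below depend only on $n$ and $h$, and do so uniformly. For their analysis, fix a valuation $V$ with $h\in|H|_V$.

### 5.1. Elements and probes

An *element of sort $i$* is a number marked with $i$. It is *valid* if the number lies in $|d_i|$. Outside the modes $i,w_1,w_2,w_3$, every element of sort $i$ is valid. Tuples have at most one entry of each sort, and are valid if all their entries are. We identify elements with tuples of length one, and write $\varepsilon$ for the empty tuple.

For $\lambda\in\{\alpha,\bar\alpha\}$, write $\lambda[a]$ if the (Dec) program for $\alpha$ halts with tag $\lambda$ on the relevant entries of $a$. The body of its output is the *certificate*. The relations $\alpha[a]$ and $\bar\alpha[a]$ are r.e. and disjoint. If $a$ is valid, one of them holds, and its certificate realizes the corresponding $p_\lambda$.

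If $\lambda[a]$ holds for every literal of a forbidden $K$, we can apply the (Con) program to the certificates. Call this computation a *test* of $K$ at $a$.

*Signal $\ell$* runs the corresponding (Sig) program on $0$. It says "no" if the output selects $\mathsf N_{s_\ell}$, and "yes" on any other output. In the modes $C_\ell\setminus\{w_\ell\}$, it halts and correctly says whether the mode is $s_\ell$.

We shall define r.e. sets $\mathrm{Dead}_1\subseteq\mathrm{Dead}_2$. Both consist of elements, except that $\mathrm{Dead}_2$ may also contain $\varepsilon$. By the recursion theorem with parameters, their definitions may use their own indices. Let $\operatorname{st}(a)$ be the stage at which $a$ enters $\mathrm{Dead}_2$ under this index, or $\infty$ if it never does.

An element, or $\varepsilon$, is *$r$-live* if it is valid and not in $\mathrm{Dead}_r$. A tuple is 1-live if its entries are.

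A *probe of level $\ell$ at $a$* consists of a demand $(\alpha,j)$ of level $\ell$, a tuple $a$ of its parameter sorts, and indices of r.e. sets $W_2,\dots,W_\ell$ of elements of sort $j$. It determines programs $g_1,\dots,g_\ell$.

The computation $g_1\cdot t$ races three branches.

* Wait for $\bar\alpha[a,t]$, with certificate $c$, and return $\langle *,c\rangle$.
* Wait for $t\in\mathrm{Dead}_1$ and return $\langle j,0\rangle$.
* Run signal 1. Return $\langle0,0\rangle$ on "no" and $\langle j,0\rangle$ on "yes".

For $r\ge2$, the computation $g_r\cdot t$ races two branches.

* Wait for $t\in W_r$ and return $\langle\text{left},[g_{r-1}\cdot t]\rangle$.
* Run signal $r$. Return $\langle\text{right},0\rangle$ on "no" and $\langle\text{left},0\rangle$ on "yes".

**A value returned by the signal branch of $g_r$ always realizes $X^r$.** In the modes $C_r\setminus\{w_r\}$, this is because the signal is truthful. In all other modes, both possible values realize $X^r$.

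Let $y_\ell$ be the result of the (Dem) program on $(0,a,g_\ell)$. If $r\ge2$ and $y_r=\langle\text{left},z\rangle$, let $y_{r-1}$ be the result of $z\cdot0$. These computations may diverge. For $r\le\ell$, the probe *reaches level $r$* if $y_\ell,\dots,y_{r+1}$ are defined and have tag left. This is an r.e. condition, and it holds vacuously for $r=\ell$.

Put $W_{>r}=W_{r+1}\cap\dots\cap W_\ell$, where $W_{>\ell}$ is the set of all elements of sort $j$.

**Lemma 6.** *Suppose a probe at a valid tuple reaches level $r$. Suppose the mode is in $C_r$, or that $r=\ell=1$ and the mode is $w_2$. If $g_r\cdot t\in|X^r|$ for all valid $t\in W_{>r}$, then $y_r$ is defined and lies in $|Y^r|$.*

*Proof.* We show by induction on $m=r,\dots,\ell$ that $g_m\cdot t\in|X^m|$ for all valid $t\in W_{>m}$. For $m>r$ the mode is in $C_{m-1}$, so signal $m$ halts and $g_m\cdot t$ is defined. The signal branch is correct. If the other branch wins, then $t\in W_{>m-1}$ and the induction hypothesis applies.

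Hence $g_\ell$ realizes $d_j\to X^\ell$. The mode is in $\Gamma_\ell$, so $y_\ell\in|Y^\ell|$. For $m>r$, if $y_m\in|Y^m|$ has tag left, then $y_{m-1}\in|Y^{m-1}|$, because the mode is in $C_{m-1}$. ∎

### 5.2. The first level

Enumerate the entry $a_i$ of a tuple $a$ into $\mathrm{Dead}_1$ in either of these cases:

* a test of some $K$ at $a$ returns the tag $i\in I(K)$;
* a probe at $a$ reaches level 1, and $y_1$ has the tag $i\in I$.

The search $\sigma_1$ races the following branches, over all tests and probes.

* Run signal 1. Return $\langle0,0\rangle$ on "no" and $\langle1,0\rangle$ on "yes".
* If a test returns tag $0$, return $\langle0,0\rangle$.
* If a probe for $(\alpha,j)$ reaches level 1 and $y_1$ has tag $0$ or $j$, return $y_1$.

**Lemma 7.** *The search $\sigma_1$ halts in every colour. In every mode, any value it returns realizes $G^1$.*

*Proof.* Signal 1 halts in every colour, which gives the first assertion.

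We next show that in a colour $i\ge1$, no valid element $a_i$ of sort $i$ lies in $\mathrm{Dead}_1$. In this mode every tuple containing $a_i$ is valid. A test at such a tuple has correct inputs, so it cannot select the false disjunct $\mathsf N_i$. For a probe at such a tuple we have $j\ne i$, so all three branches of $g_1$ are correct, and the signal branch halts. Lemma 6 gives $y_1\in|Y^1|$ if the probe reaches level 1. Again the tag is not $i$.

An output of $\sigma_1$ with tag $c$ can be incorrect only in colour $c$. The signal branch is therefore correct. In colour $0$ all tuples are valid, so no test returns tag $0$.

Finally consider a probe reaching level 1, in colour $0$ or $j$. Its parameter tuple is valid. For valid $t$, the value $g_1\cdot t$ is defined and correct, since in colour $j$ the second branch is excluded by what we just proved. Thus $y_1\in|Y^1|$. In colour $0$ its tag is not $0$. In colour $j$, if its tag is $j$, its body realizes $\mathsf M_j\to f$. ∎

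**Lemma 8.** *Suppose $\sigma_1$ diverges.*

* *(a) In mode $w_1$, if a probe for $(\alpha,j)$ at a 1-live tuple $a$ reaches level 1, then some 1-live $t\in W_{>1}$ satisfies $\alpha[a,t]$. The same holds in mode $w_2$ for probes of level 1.*
* *(b) In modes $w_1$ and $w_2$, the 1-live elements with the relations $\alpha[\,\cdot\,]$ form a sorted model.*

*Proof.* (a) Otherwise every valid $t\in W_{>1}$ satisfies $\bar\alpha[a,t]$ or lies in $\mathrm{Dead}_1$. So $g_1\cdot t$ is defined. It is correct, since $\mathsf N_0$ and $\mathsf N_j$ hold in waiting modes. Lemma 6 gives $y_1\in|Y^1|$. A tag in $I$ puts an entry of $a$ into $\mathrm{Dead}_1$. A tag $0$ or $j$ makes $\sigma_1$ halt. Both are impossible.

(b) Part (a) gives the level 1 demands. If a forbidden conjunction held at a 1-live tuple, its test would return a tag in $I(K)\cup\{0\}$. This gives the same contradictions. ∎

### 5.3. Definitions for the upper levels

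A probe of level at least 2 at $a$ is *ranked* if $W_2$ is given by the canonical index of the r.e. set

$$
\{t:\bar\alpha[a,t]\ \text{ or }\ \operatorname{st}(t)<\operatorname{st}(a)\}.
$$

Let $\delta=(\alpha,j)$ be a demand of level $\ell\in\{2,3\}$, and let $W$ be an r.e. set of elements of sort $j$, given by an index. At each parameter $a$, form the probe with

$$
W_\ell=\{t: t\in W\ \text{ or }\ t\in\mathrm{Dead}_{\ell-1}\ \text{ or }\ \bar\alpha[a,t]\},
$$

taking it to be ranked if $\ell=3$. Let $\Diamond_\delta W$ be the set of $a$ for which this probe reaches level $\ell-1$. This set is r.e., uniformly in the data.

A *route of level $\ell$* is a sequence of level $\ell$ demands $\delta_0,\dots,\delta_m$, with $\delta_i=(\alpha_i,j_i)$, such that $\delta_0$ has no parameter and $\delta_{i+1}$ has parameter sort $j_i$. A *walk* along it is a sequence $t_0,\dots,t_m$ with $\alpha_0[t_0]$ and $\alpha_{i+1}[t_i,t_{i+1}]$ for all $i<m$. A walk is $r$-live if its entries are. The route *certifies* $W$ if

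$$
\varepsilon\in\Diamond_{\delta_0}\cdots\Diamond_{\delta_m}W.
$$

This is again an r.e. condition. The *counting route to $m$* consists of the Zero demand followed by $m$ Succ demands.

Let $a$ have a path sort. Let $\lambda$ be a literal in two variables, one of the sort of $a$ and one of the final sort of the counting route to $m$. Say that $a$ is *committed to $\lambda(\cdot,m)$* if the level 2 counting route to $m$ certifies $\{t:\lambda[a,t]\}$.

Call $a$ *refuted* if there are $m,z$ such that $a$ is committed to $(\cdot\ne m')$ for every $m'<z$, and one of the following holds:

* $J_0(m,z)$, and $a$ is committed to $\neg B(\cdot,m)$;
* $J_1(m,z)$, and $a$ is committed to $B(\cdot,m)$.

The set $\mathrm{Dead}_2$ consists of $\mathrm{Dead}_1$, the refuted elements, and all $a$ at which some ranked probe reaches level 1. Every clause is r.e., as the recursion theorem requires.

For $r=2,3$, the search $\sigma_r$ races the following branches.

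1. Run signal $r$. Return $\langle\text{right},0\rangle$ on "no" and $\langle\text{left},0\rangle$ on "yes".
2. If a probe reaches level $r$, and $y_r$ is defined with a tag other than left, return $\langle\text{right},0\rangle$.
3. If the event $E_r$ occurs, return $\langle\text{left},[\sigma_{r-1}]\rangle$.

The two r.e. events are:

* $E_2$: either $\sigma_1$ halts or $\varepsilon\in\mathrm{Dead}_2$.
* $E_3$: for each $m\le n$, the level 3 counting route to $m$, followed by the appropriate Root demand, certifies the set of all elements of sort $u$.

Define $e_n\cdot h$ to be the result of $\sigma_3$.

### 5.4. Verification

Say that we are *stalled at $r$* if the mode is $w_r$ and $\sigma_r$ diverges. If we are stalled at 2, then $E_2$ fails, so $\sigma_1$ diverges and $\varepsilon$ is 2-live. Thus, when we are stalled at 1 or 2, Lemmas 8 and 4 give a model $\mathfrak M\models U$ and a map $\pi$ on the 1-live elements.

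**Lemma 9.** *Suppose we are stalled at 2. If a ranked probe for $(\alpha,j)$ at a 2-live $a$ reaches level 2, then some 2-live $t\in W_{>2}$ satisfies $\alpha[a,t]$.*

*Proof.* We have $\operatorname{st}(a)=\infty$. If there is no such $t$, every valid $t\in W_{>2}$ therefore lies in $W_2$. Then $g_2\cdot t$ is defined. It is correct, because in mode $w_2$ every pair tagged left or right realizes $X^2$.

By Lemma 6, $y_2$ is defined. Its tag is left, since $\sigma_2$ diverges. So the probe reaches level 1 and $a\in\mathrm{Dead}_2$, a contradiction. ∎

The next lemma is the central step. In one mode, a statement about *all* walks forces an r.e. event. In another mode, the same event guarantees the *existence* of a walk.

**Lemma 10.** *Fix a route of level $\ell\in\{2,3\}$ and an r.e. set $W$.*

* *(a) If we are stalled at $\ell-1$ and the route certifies $W$, then some $(\ell-1)$-live walk along it ends in $W$.*
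* *(b) If we are stalled at $\ell$ and every $(\ell-1)$-live walk along it ends in $W$, then the route certifies $W$.*

*Proof.* Here "live" means $(\ell-1)$-live. Let $\delta=(\alpha,j)$ be a demand of level $\ell$, and let $W'$ be r.e.

(a) Suppose $a\in\Diamond_\delta W'$ is live. Lemma 8(a) for $\ell=2$, or Lemma 9 for $\ell=3$, gives a live $t\in W_\ell$ with $\alpha[a,t]$. By the definition of $W_\ell$, we have $t\in W'$. Start from $\varepsilon$, which is live, and apply this along the route.

(b) Suppose $a$ is valid and every live $t$ with $\alpha[a,t]$ lies in $W'$. Then $W_\ell$ contains every valid $t$. So $g_\ell\cdot t$ is defined, and it realizes $X^\ell$ because the mode is $w_\ell$. By Lemma 6, $y_\ell$ is defined. Its tag is left since $\sigma_\ell$ diverges. Hence $a\in\Diamond_\delta W'$.

Downward induction on $i$ now shows that every live walk along $\delta_0,\dots,\delta_i$ ends in $\Diamond_{\delta_{i+1}}\cdots\Diamond_{\delta_m}W$. One more application, with $a=\varepsilon$, finishes the proof. ∎

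**Lemma 11.** *Let $a$ be a 1-live element of a path sort.*

* *(a) If we are stalled at 1, then $a$ is not refuted.*
* *(b) If we are stalled at 2 and $\pi(a)$ is nonstandard, then $a$ is refuted.*

*Proof.* In both cases, every 1-live walk along the counting route to $m$ ends in an element with $\pi$-value $m$.

(a) By Lemma 10(a), a commitment to $\lambda(\cdot,m)$ implies $\mathfrak M\models\lambda(\pi(a),m)$. A refutation would contradict (U).

(b) By Lemma 10(b), $\mathfrak M\models\lambda(\pi(a),m)$ implies a commitment to $\lambda(\cdot,m)$. So $a$ is committed to every inequality $(\cdot\ne m)$. For each $m$ it is also committed to at least one of $B(\cdot,m)$ and $\neg B(\cdot,m)$.

Enumerate the commitments of $a$. The set of $m$ for which $B(\cdot,m)$ appears first is computable. If $a$ were not refuted, this set would contain $P_0$ and avoid $P_1$. That contradicts inseparability. ∎

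**Lemma 12.** *If we are stalled at 1, then $E_2$ does not occur.*

*Proof.* Since $\varepsilon$ is 1-live, it suffices to show that no member of $\mathrm{Dead}_2$ is 1-live. Otherwise take a 1-live member $a$ with $\operatorname{st}(a)$ least. It is not in $\mathrm{Dead}_1$, and it is not refuted, by Lemma 11(a). So a ranked probe at $a$ reaches level 1.

Lemma 8(a) gives a 1-live $t\in W_2$ with $\alpha[a,t]$. As the probe is ranked, $\operatorname{st}(t)<\operatorname{st}(a)$. This contradicts minimality. ∎

**Lemma 13.** *If we are stalled at 2 and $E_3$ occurs, then each of $T_0,\dots,T_n$ has a $V''$-computable path.*

*Proof.* Fix $m\le n$. Lemma 10(a) gives a 2-live $a_0$ of sort $u$ with $\pi(a_0)=\operatorname{root}(m)$.

Apply Lemma 9 to ranked level 2 probes for the two $R$-demands. It shows that every 2-live $a$ of a path sort has a 2-live $t$ of the other path sort with $R[a,t]$. Always choosing the least such $t$ gives a sequence $a_0,a_1,\dots$. By Lemma 11(b), every $\pi(a_i)$ is standard. Since $R$ is correct on numerals, these values are the nodes of a path through $T_m$.

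Validity is $\Pi^0_2$ in $V$, while the Dead sets and the relations $\lambda[\,\cdot\,]$ are r.e. So $(a_i)$ is $V''$-computable. To compute $\pi(a_i)$, search for a number $z$ and a 1-live walk along the counting route to $z$ whose last entry satisfies the equality atom with $a_i$. Such a walk exists exactly for $z=\pi(a_i)$, because $\pi$ is onto on the main sorts. ∎

*Proof of Proposition 5.* We show, for $r=2$ and then $r=3$, that any value of $\sigma_r$ realizes $G^r$.

Branch 1 is correct for the same reason as the signal branch of $g_r$.

Branch 2 could be incorrect only in mode $s_r$. In that mode all elements are valid and $g_r$ is total with correct values. Lemma 6 gives $y_r\in|Y^r|$, which forces the tag left. So branch 2 never returns in that mode.

Branch 3 is correct outside $C_{r-1}$. Inside $C_{r-1}$, it is correct provided $\sigma_{r-1}$ halts, by Lemma 7 or by the case $r=2$. Signal $r-1$ ensures halting except in mode $w_{r-1}$. So an error requires that $E_r$ occurs while we are stalled at $r-1$. Lemma 12 excludes this for $r=2$. Lemma 13 and the hypothesis on the trees exclude it for $r=3$.

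It remains to show that $\sigma_3$ halts. Signal 3 ensures this outside mode $w_3$. If we were stalled at 3, Lemma 10(b) would give $E_3$, and $\sigma_3$ would halt after all. ∎

## 6. Refuting $\Phi$

Each program $x$ determines a mode as follows.

* Run $x\cdot3$. The mode is $w_3$ if this diverges, and $s_3$ if it returns $0$.
* Otherwise run $x\cdot2$. The mode is $w_2$ if this diverges, and $s_2$ if it returns $0$.
* Otherwise run $x\cdot1$. The mode is $w_1$ if this diverges, and the colour $\min(x\cdot1,k)$ if it halts.

Running $x$ eventually reveals any mode that is not a waiting mode. If the mode lies in $C_\ell\setminus\{w_\ell\}$, running $x$ eventually reveals this fact and whether the mode is $s_\ell$.

The *secret* $\mu$ is $x\cdot0$ if that is defined, and $0$ otherwise.

Let $Z$ be a set of nodes *without dead ends*: each member has a child in $Z$. Identify $\mathbb N^k$ with $\mathbb N$. Define $V_{x,Z}$ by giving the reserved variables values $\varnothing$ or $\mathbb N$ that produce the mode of $x$, and by putting

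$$
V_{x,Z}(f)=\mathbb N\setminus\{\mu\},\qquad
V_{x,Z}(q_i)=\begin{cases}\{\mu\}&\text{in colour }i,\\ Z&\text{in mode }w_2\text{, if }i\in\{u,v\},\\ \mathbb N&\text{otherwise,}\end{cases}
$$

$$
V_{x,Z}(p_\lambda)=\begin{cases}\{c\in\mathbb N^k:\mathbb N\models\lambda(c)\}&\text{in waiting modes},\\ \{c\in\mathbb N^k:c_i=\mu\}&\text{in a colour }i\in I(\lambda),\\ \mathbb N^k&\text{otherwise.}\end{cases}
$$

Say that $Z$ *covers* $x$ if either $x\cdot3$ diverges, or it halts in exactly $N$ steps and $\operatorname{root}(0),\dots,\operatorname{root}(N)\in Z$.

**Lemma 14.** *There is a total computable function $h$ such that $h(x)\in|H|_{V_{x,Z}}$ whenever $Z$ has no dead ends and covers $x$.*

*Proof.* The hypotheses (Sig) are realized by running $x$. Each other hypothesis is realized by racing a *regular* procedure against a *fallback*. We check that on correct inputs any value of either is correct, and that at least one halts.

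**(Dec).** On input $(t_i)$, the regular procedure computes $c_i=t_i\cdot0$ for $i\in I(\alpha)$, and sets the other coordinates to $0$. It returns $\langle\lambda,c\rangle$, where $\lambda\in\{\alpha,\bar\alpha\}$ is true of $c$ in $\mathbb N$. This is correct in every mode, and it halts in the waiting modes.

The fallback waits until a mode that is not a waiting mode is revealed. It returns $\langle\alpha,c\rangle$, where $c_i=t_i\cdot0$ if the mode is a colour $i\in I(\alpha)$, and all other coordinates are $0$.

**(Con).** On input $(c^\lambda)_{\lambda\in K}$, the regular procedure looks for a sort $i$ and two literals containing $x_i$ whose tuples differ in coordinate $i$. It then returns $\langle i,0\rangle$. This is correct, because in colour $i$ both coordinates would equal $\mu$. In a waiting mode such a difference exists, since otherwise the tuples would combine to satisfy $K$ in $\mathbb N$.

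The fallback waits until a mode that is not a waiting mode is revealed. It returns $\langle i,0\rangle$ for some $i\in I(K)\cup\{0\}$ different from that mode.

**(Dem).** Fix a demand $(\alpha,j)$ of level $\ell$. For $r\le\ell$, the fallback $\mathrm{fb}_r$ waits until the mode is seen to lie in $C_r\setminus\{w_r\}$.

* For $r=1$, it returns $\langle j,0\rangle$ in colour $0$, and $\langle0,0\rangle$ otherwise.
* For $r\ge2$, it returns $\langle\text{left},0\rangle$ in mode $s_r$, and $\langle\text{right},0\rangle$ otherwise.

Any value of $\mathrm{fb}_r$ realizes $Y^r$.

Let $(t_i)_{i\in I}$ and $g$ be the last two components of a correct input. The regular procedure computes $a_i=t_i\cdot0$ for $i\in I$. It searches by dovetailing for a number $b$ such that $\mathbb N\models\alpha(a,b)$ and $g\cdot[b]$ is defined. It then returns $F_\ell(g\cdot[b])$, with $F_\ell$ defined below.

There is one restriction. For a Root demand, where $a$ is a single number, the procedure returns only if $x\cdot3$ has not halted within $a$ steps.

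Define the partial function $F_1$ by

$$
\begin{aligned}
F_1\langle0,z\rangle&=\langle0,0\rangle,\\
F_1\langle j,z\rangle&=\langle j,[b]\rangle,\\
F_1\langle *,c\rangle&=\begin{cases}\langle i,0\rangle&\text{for the least }i\in I\text{ with }c_i\ne a_i,\\ \langle j,[b]\rangle&\text{if there is no such }i\text{ and }c_j\ne b.\end{cases}
\end{aligned}
$$

It is undefined in all other cases. For $r\ge2$, define a total function by

$$
F_r\langle\text{left},z\rangle=\big\langle\text{left},[\,\text{race }F_{r-1}(z\cdot0)\text{ against }\mathrm{fb}_{r-1}\,]\big\rangle,
$$

and $F_r(y)=\langle\text{right},0\rangle$ when $y$ has any other tag.

Observe that $[b]\in|d_j|$ in every mode $w_r$ with $r<\ell$. The only nontrivial case is a Root demand in mode $w_2$. There the restriction and the covering assumption give $b=\operatorname{root}(a)\in Z$.

*Claim. Let $r\le\ell$, and let $y$ be a number such that $[b]\in|d_j|$ implies $y\in|X^r|$. Then any value of $F_r(y)$ realizes $Y^r$.*

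For $r=1$, consider the three ways in which the output could be wrong.

* The tag is $0$ and the colour is $0$. Then $[b]\in|d_j|$, so $y$ is correct and cannot have tag $0$.
* The tag is $i\in I$ and the colour is $i$. Again $y=\langle *,c\rangle$ is correct. So $c_i=\mu=a_i$, contrary to the choice of $i$.
* The output is $\langle j,[b]\rangle$, the colour is $j$, and $b=\mu$. Again $y$ is correct. So its tag is not $j$, and if $y=\langle *,c\rangle$ then $c_j=b$. Neither clause producing this output applies.

Note also that in a waiting mode, $F_1$ is defined on all of $|X^1|$. Indeed, a tuple $c$ satisfying $\bar\alpha$ must differ from $(a,b)$ in some coordinate in $I(\alpha)$.

Now let $r\ge2$. An output tagged right is wrong only in mode $s_r$. There $[b]\in|d_j|$, so $y$ is correct and has tag left.

For $y=\langle\text{left},z\rangle$, only modes in $C_{r-1}$ matter. In these modes, $[b]\in|d_j|$ implies $z\cdot0\in|X^{r-1}|$. By induction, any value of the race realizes $Y^{r-1}$. The fallback halts unless the mode is $w_{r-1}$. In that mode $[b]\in|d_j|$, so $z\cdot0\in|X^{r-1}|$ and $F_{r-1}(z\cdot0)$ is defined. This proves the claim.

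The claim with $y=g\cdot[b]$ shows that the regular procedure is correct. We race it against $\mathrm{fb}_\ell$. A correct input exists only in the modes $\Gamma_\ell$. So it remains to show that the regular procedure halts in mode $w_\ell$, and also in mode $w_2$ when $\ell=1$.

In these modes the $a_i$ are defined, and some $b$ satisfies $\mathbb N\models\alpha(a,b)$ and $[b]\in|d_j|$. For an $R$-demand this holds because $a\in Z$ and $Z$ has no dead ends. The other demands are true in $\mathbb N$, and for them $V_{x,Z}(q_j)=\mathbb N$. Hence the search finds some $b$.

If $\ell=1$, then every $[b]$ lies in $|d_j|$, so $F_1(g\cdot[b])$ is defined. If $\ell\ge2$, then $F_\ell$ is total. The restriction on Root demands is always met in mode $w_3$. ∎

**Proposition 15.** *From any $e$ one can compute $x=x(e)$ with the following property. For every $Z$ without dead ends that covers $x$, the value $e\cdot x$ is undefined or lies outside $|\Phi|_{V_{x,Z}}$.*

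*Proof.* Consider the partial computations

$$
o_3=(e\cdot x)\cdot h(x),\qquad o_{r-1}=\operatorname{body}(o_r)\cdot0\quad(r=3,2,1).
$$

By the recursion theorem, choose $x$ computably from $e$ so that:

* for $r=2,3$, the computation $x\cdot r$ evaluates $o_r$ and returns $1$ if its tag is left, and $0$ otherwise;
* $x\cdot1$ computes the tag of $o_1$;
* $x\cdot0$ computes $o_0$.

Suppose $e\cdot x\in|\Phi|$. By Lemma 14, $o_3\in|G^3|$. If its tag were right, the mode would be $s_3$ and $o_3$ would be incorrect. So its tag is left, the mode is in $C_2$, and $o_2\in|G^2|$.

In the same way, the mode is in $C_1$ and $o_1\in|G^1|$. The mode is then the colour given by the tag of $o_1$. Hence $o_0\in V_{x,Z}(f)=\mathbb N\setminus\{\mu\}$. But $\mu=o_0$. ∎

*Proof of Theorem 3.* We first prove the "if" directions. For (a), use Proposition 5 directly. For the others, from a definition of an arithmetical valuation or family we can compute $c$ such that $V''\le_T\varnothing^{(c)}$ for all its members $V$. Then $e_n$ realizes $\Phi$ under these valuations whenever $n\ge\kappa(c)$. Now apply Lemma 2.

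For the converse in (a), suppose every $T_n$ has a path. The set of all nodes on paths has no dead ends and covers every $x$. Proposition 15, applied to constant programs, shows that $\Phi\notin L_{\rm abs}$.

For the remaining converses, let $Z_c$ be the set of nodes on $\varnothing^{(c)}$-computable paths. It has no dead ends. The family $(V_{x,Z_c})_x$ is arithmetical, with a definition computable from $c$.

If $\kappa(c)=\infty$, then $Z_c$ covers every $x$. Proposition 15 gives $\Phi\notin L_{\rm irr}$. This proves (d).

If $\Phi\in L_{\rm eff}$, we can compute from $c$ an index $i_c$ such that $i_c\cdot x\in|\Phi|_{V_{x,Z_c}}$ for all $x$. By Proposition 15, $Z_c$ does not cover $x(i_c)$. Thus $x(i_c)\cdot3$ halts, say in $N(c)$ steps, and $Z_c$ omits some $\operatorname{root}(n)$ with $n\le N(c)$. So $\kappa(c)\le N(c)$, and $N$ is total computable. This proves (c).

If $\Phi\in L_{\rm unif}$, we can take $i_c$, and hence $N(c)$, independent of $c$. This proves (b). ∎

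## 7. Complexity

We use two standard facts. Well-foundedness of primitive recursive trees is $\Pi^1_1$-complete. Every uniformly $\Pi^0_1$ sequence of subsets of $\mathbb N^{\mathbb N}$ is, effectively, the sequence of path sets of a primitive recursive sequence of trees.

**Lemma 16.** *From a computable sequence of arithmetical formulas $\theta_c(n)$ one can compute a primitive recursive sequence of trees $(T_n)$ and a total computable function $\nu$ such that:*

* *if $\theta_c(n)$ is true, then $T_n$ has a $\varnothing^{(\nu(c))}$-computable path;*
* *every path of $T_n$ computes $\varnothing^{(c)}$ for some $c$ such that $\theta_c(n)$ is true.*

*Proof.* Consider the following arithmetical statement about sets $A_0,\dots,A_c$:

$$
\theta_c(n)\ \wedge\ A_0=\varnothing\ \wedge\ \bigwedge_{i<c}A_{i+1}=A_i'.
$$

Put it in prenex form and Skolemize. The codes of the sets together with Skolem functions form a $\Pi^0_1$ class $\mathcal P_{n,c}$, uniformly in $n$ and $c$. This class is empty if $\theta_c(n)$ is false, and each of its members computes $\varnothing^{(c)}$.

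If $\theta_c(n)$ is true, least witnesses give a member computable from $\varnothing^{(\nu(c))}$. Here $\nu(c)$ is computed from $c$ and the number of quantifiers. Let the paths of $T_n$ be the sequences $\langle c\rangle^\frown p$ with $p\in\mathcal P_{n,c}$. ∎

*Proof of Theorem 1.*

**Upper bounds.** The relation $e\in|\varphi|_V$ is arithmetical in $V$, effectively in $\varphi$. So $L_{\rm abs}$ is $\Pi^1_1$.

For a fixed instance and a fixed $e$, each of the following is an arithmetical sentence that can be found effectively:

* $e$ realizes the instance;
* $e$ computes a realizer from the code of the instance;
* the universal closure of the instance is realizable.

So $L_{\rm unif}$ and $L_{\rm eff}$ are $\Sigma^0_2(\varnothing^{(\omega)})$, and $L_{\rm irr}$ is $\Pi^0_1(\varnothing^{(\omega)})$.

**Part 1.** Apply Theorem 3(a) to a constant sequence of trees.

**Parts 3 and 5.** The correctness of a given finite computation with oracle $\varnothing^{(\omega)}$ is expressed by an arithmetical sentence. So a $\Pi^0_1(\varnothing^{(\omega)})$ statement can effectively be written as "all $\theta_c$ are false", for a computable sequence of sentences $\theta_c$.

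Apply Lemma 16. If all $\theta_c$ are false, the trees have no paths, and $\Phi\in L_{\rm abs}$. If some $\theta_c$ is true, then $\kappa(\nu(c))=\infty$, and $\Phi\notin L_{\rm irr}$.

**Part 2.** In the same way, a $\Sigma^0_2(\varnothing^{(\omega)})$ statement can effectively be written as

$$
\text{there is }m\text{ such that }\psi_{m,b}\text{ is false for all }b,\tag{$\ast$}
$$

for a computable family of sentences $\psi_{m,b}$. Put

$$
\Psi_{e,c}=\bigwedge_{m\le e}\ \bigvee_{b\le c}\psi_{m,b}.
$$

If $m_0$ witnesses $(\ast)$, then $\Psi_{e,c}$ is false whenever $e\ge m_0$. If $(\ast)$ fails, then for each $e$ the sentence $\Psi_{e,c}$ is true for all large $c$.

For $L_{\rm unif}$, apply Lemma 16 to

$$
\theta_c(n)=\bigvee_{e\le c}(\Psi_{e,c}\wedge n\le e).
$$

If $m_0$ witnesses $(\ast)$, then $T_{m_0}$ has no path, so $\kappa$ is bounded. If $(\ast)$ fails, every $T_n$ has an arithmetical path, so $\kappa$ is unbounded. Theorem 3(b) gives the reduction.

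For $L_{\rm eff}$, use instead

$$
\theta_c(n)=\bigvee_{e\le c}\big(\Psi_{e,c}\wedge\text{“program }e\text{ is total”}\wedge n\le e\cdot c\big).
$$

Suppose $m_0$ witnesses $(\ast)$. A $\varnothing^{(d)}$-computable path can compute $\varnothing^{(c)}$ only if $c\le d$. Therefore, with $\max\varnothing=0$,

$$
\kappa(d)\le1+\max\{e\cdot c: c\le d,\ e<m_0,\ e\text{ total}\}.
$$

This bound is computable, as it involves a fixed finite set of total programs.

Suppose $(\ast)$ fails. Then for each total $e$ we have $\kappa(\nu(c))>e\cdot c$ for all large $c$. If a computable $\beta$ bounded $\kappa$, an index for $\beta\circ\nu$ would contradict this. Theorem 3(c) gives the reduction.

**Part 4.** The set $L_{\rm unif}$ is hyperarithmetical and $L_{\rm abs}$ is not. Parts 2 and 3 give $L_{\rm eff}\ne L_{\rm irr}$.

Finally, apply Lemma 16 with $\theta_c(n)$ the formula $n\le c$. Then $\kappa(c)\le c+1$. Every $T_n$ has an arithmetical path, so $\kappa$ is unbounded. Hence $\Phi\in L_{\rm eff}\setminus L_{\rm unif}$. ∎

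Markov's arithmetic is $\mathsf{MA}=\mathsf{HA}+\mathsf{MP}+\mathsf{ECT}_0$, that is, Heyting arithmetic with Markov's principle and extended Church's thesis. Let $\Lambda$ be the set of propositional formulas all of whose arithmetical instances are provable in $\mathsf{MA}$.

**Corollary 17.** *The logic $\Lambda$ is undecidable, and it omits some absolutely realizable formula.*

*Proof.* We use these standard facts [T, §3.2]:

* The theorems of $\mathsf{MA}$ are realizable.
* $\mathsf{MA}$ proves that every formula is equivalent to its own realizability.
* Over $\mathsf{HA}+\mathsf{MP}$, the formula "$e$ realizes $A$" is equivalent to a negative formula. So it is provable there whenever it is provable in $\mathsf{PA}$.

The first fact gives $\Lambda\subseteq L_{\rm irr}$. Since $\Lambda$ is $\Pi^0_2$, Theorem 1(5) shows that $L_{\rm abs}\not\subseteq\Lambda$.

Given a machine, let every $T_n$ consist of the empty string and the strings $0^s$ such that the machine has not halted within $s$ steps. If the machine never halts, all trees have a computable path. Then $\Phi\notin L_{\rm irr}$, so $\Phi\notin\Lambda$.

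If it halts, then $T_0$ is provably finite. For this fixed $\Phi$, the proof of Proposition 5 uses only sets arithmetical in $V$ and arithmetical induction. So $\mathsf{ACA}_0$ proves $\forall V\,(e_0\in|\Phi|_V)$. Since $\mathsf{ACA}_0$ is conservative over $\mathsf{PA}$, for each arithmetical instance of $\Phi$, $\mathsf{PA}$ proves that a specific numeral realizes it. The last two facts show that $\mathsf{MA}$ proves the instance.

Thus $\Phi\in\Lambda$ exactly when the machine halts. ∎
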